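\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\epsilon}
\newcommand{\amb}{{\mathrm{amb}}}
\newcommand{\polylog}{{\mathrm{polylog}}}
\newcommand{\X}{{\mathsf X}}
\newcommand{\Y}{{\mathsf Y}}
\newcommand{\V}{{\mathsf V}}
\newcommand{\step}[1]{\par\fbox{\parbox{0.97\textwidth}{#1}}\par}

\title{A Ladder of Condensers, with applications to Mergers and Extractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe a new way to compose condensers with short seeds, and obtain the following explicit constructions.
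\begin{enumerate}
\item A merger for $\Lambda$ blocks of any length, with output entropy rate $1-\delta$ and error $\eps$, whose seed has $O(j\log(j/\eps))$ bits, where $j=\log(\Lambda/\delta)$. The merger of Dvir, Kopparty, Saraf and Sudan uses $(1/\delta)\log(2\Lambda/\eps)$ bits, so the dependence on $\delta$ improves exponentially.
\item A strong extractor for $n$-bit sources of min-entropy $k$, with the optimal entropy loss $2\log(1/\eps)+O(1)$ and a seed of $O(\log n+\log k\cdot\log(\log k/\eps))$ bits. For $\eps\geq 1/\polylog(n)$ this is $O(\log n\log\log n)$. Earlier constructions needed $(\log n)^{2-o(1)}$ bits when $k=n^{\Omega(1)}$.
\item An extractor with seed length $O(\log n)$, error $1/\polylog(n)$ and entropy loss $k/n^{1/\log\log n}$. The smallest loss previously known for this seed length was $k/\polylog(n)$.
\end{enumerate}
The construction runs in rounds. Next to its partial output it stores digests of the source, of geometrically increasing lengths and accuracies. One very short seed suffices to shorten and sharpen all the digests at once, so a round costs $O(\log\log n)$ random bits where earlier methods spent $\Omega(\log n)$.
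\end{abstract}

\section{Introduction}
\label{sec:intro}

This paper studies how many truly random bits an efficient procedure needs in order to recover almost all of the entropy of a weak random source.

Dvir, Kopparty, Saraf and Sudan~\cite{DKSS} used the method of multiplicities to prove three main results: a lower bound for Kakeya sets over finite fields, a merger whose seed does not depend on the block length, and an extractor with logarithmic seed and sub-linear entropy loss. Their Kakeya bound was within a factor of two of the truth, and Bukh and Chao~\cite{BC} have since removed that factor. The other two results are much further from optimal. In both of them the fraction of entropy that is lost decreases only polynomially with the seed length, while for a random function it decreases exponentially. We improve both results so that it decreases almost exponentially.

\subsection{Mergers}

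A merger receives $\Lambda$ arbitrarily correlated blocks of $N$ bits, an unknown one of which is uniform. With the help of a short seed it must produce one $N$-bit block that is $\eps$-close to having min-entropy $(1-\delta)N$. The notion is due to Ta-Shma~\cite{TaShma}, and it underlies the extractors of~\cite{LRVW,DW,DKSS}. It is shown in~\cite{DKSS} that the curve merger of Dvir and Wigderson~\cite{DW} works with a seed of $(1/\delta)\log(2\Lambda/\eps)$ bits. We prove the following (see Theorem~\ref{thm:merger}).

{\bf Informal Theorem [Merger]:} {\em A seed of $O(j\log(j/\eps))$ bits, where $j=\log(\Lambda/\delta)$, suffices to merge $\Lambda$ blocks explicitly into one block of entropy rate $1-\delta$.}

For constant $\Lambda$ and $\eps$ the seed length drops from $\Theta(1/\delta)$ to $O(\log(1/\delta)\log\log(1/\delta))$. (For constant $\delta$ and growing $\Lambda$, the bound of~\cite{DKSS} remains the better one.)

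\subsection{Extractors}

An extractor uses a $d$-bit seed to turn any $n$-bit source of min-entropy $k$ into $m$ bits that are $\eps$-close to uniform. It is strong if this remains true when the seed is revealed, and $k-m$ is its entropy loss. A random function is a strong extractor with $d=O(\log(n/\eps))$ and loss $2\log(1/\eps)+O(1)$, and this loss is the smallest possible~\cite{RT}.

Lu, Reingold, Vadhan and Wigderson~\cite{LRVW} and Guruswami, Umans and Vadhan~\cite{GUV} extract any constant fraction of the entropy explicitly with a logarithmic seed. The loss was lowered to $k/\polylog(n)$ in~\cite{DKSS}, and Ta-Shma and Umans~\cite{TU} matched this with a more direct construction. Optimal loss is achieved in~\cite{GUV} with a seed of $\log n+O(\log k\cdot\log(k/\eps))$ bits, which is still the bound in current use (see, for example, \cite[Section 2.5]{Li}). Repeating the extractor of~\cite{DKSS} instead saves only a factor of about $\log\log n$. We know of no better explicit constructions. We improve both ends of this tradeoff (see Theorems~\ref{thm:all} and~\ref{thm:tradeoff}).

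{\bf Informal Theorem [Extractor]:} {\em Let $\eps\geq1/\polylog(n)$. For every $k$, optimal entropy loss is achieved explicitly with a seed of $O(\log n\log\log n)$ bits, and entropy loss $k/n^{1/\log\log n}$ with a seed of $O(\log n)$ bits.}

The table compares the bounds for constant error.
\begin{center}
\begin{tabular}{|l|c|c|}
\hline
Construction & Seed length & Entropy loss\\
\hline
\cite{DKSS,TU} & $O(\log n)$ & $k/\polylog(n)$\\
Theorem~\ref{thm:tradeoff} & $O(\log n)$ & $k/n^{1/\log\log n}$\\
\hline
\cite{GUV} & $O(\log n+\log^2k)$ & $O(1)$\\
Theorem~\ref{thm:all} & $O(\log n+\log k\log\log k)$ & $O(1)$\\
\hline
Random function & $O(\log n)$ & $O(1)$\\
\hline
\end{tabular}
\end{center}

In particular, logarithmic seed and optimal loss are now attained together for all $k\leq n^{O(1/\log\log n)}$. For larger $k$ we miss the optimal seed length by a factor of at most $O(\log\log n)$, which we have not been able to remove.

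\subsection{Technique: A ladder of digests}

The usual way to reduce entropy loss is the repeated extraction of Wigderson and Zuckerman~\cite{WZ}. One extracts a constant fraction of the entropy that remains, and starts again. Each repetition must find a small amount of entropy in a long string, and must make its output very nearly uniform. Either task can cost $\Omega(\log n)$ seed bits. We avoid both costs.

Suppose that $U$ is the output so far, and that at most $w$ bits of entropy remain given $U$. To avoid the first cost we store strings $V_1,V_2,\ldots$ computed from the source, which we call {\em digests}. The digest $V_i$ has length $O(16^iw)$, and only about $w/16^i$ bits of entropy remain given $U$ and $V_i$. Most of the remaining entropy is thus present at constant rate in $V_1$, and a very short seed moves a constant fraction of it into $U$. We then rebuild the ladder of digests for a smaller $w$ by the rule
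\[
V_i\ \longleftarrow\ \bigl(V_{i-1},\,C_s(V_{i+1})\bigr).
\]
Here $C$ is a condenser that shortens its input by a factor of $256$ and misses a $1/256$ fraction of the entropy. It is only responsible for the entropy that $V_{i-1}$ misses. The new $V_i$ is therefore both shorter and more accurate than the old one, and one seed $s$ serves all $i$.

To avoid the second cost we never ask that $U$ be close to uniform. We let its entropy fall short of its length by $O(w)$. When this deficiency becomes too large, we spend a suffix of $U$ to reduce it by a third, and we return that suffix to the digests.

The building blocks are variants of known ones. Our basic condenser adapts the point--line condenser of Zuckerman~\cite{Zuc}, which followed the constant-seed condensers of~\cite{BKSSW,Raz}. We amplify it by the repeated condensing of Reingold, Shaltiel and Wigderson~\cite{RSW}. Using part of a high-entropy source to take a step on an expander goes back to Goldreich and Wigderson~\cite{GW}, and keeping the spent bits in a buffer is as in~\cite{CRVW}. Correcting errors at all scales at once, with gadgets of constant accuracy, is an idea we take from the sorting network of Ajtai, Koml\'os and Szemer\'edi~\cite{AKS}. The new ingredient is the ladder, together with the schedule that combines it with these blocks.

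\paragraph{Organization of this paper.}
Section~\ref{sec:prelims} sets up a combinatorial language for condensers. Section~\ref{sec:blocks} gives the building blocks, and Section~\ref{sec:ladder} assembles them into our main condenser. Mergers are derived from it in Section~\ref{sec:merger}, and extractors in Section~\ref{sec:extractor}.

\section{Preliminaries}
\label{sec:prelims}

Our analysis keeps track of nothing but upper bounds on the sizes of fibers. Such bounds survive when points are deleted from the source, which makes errors easy to account for.

\subsection{Basic definitions}

Logarithms are to base $2$, and bit strings are added over $\F_2$. We identify $\F_{2^r}$ linearly with $\bits^r$; such a representation can be found deterministically in time polynomial in $r$~\cite{Shoup}. Strings that are shorter than required are padded with zeros. Throughout, $0<\delta,\eps\leq1/4$.

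An {\em $(n,k)$-source} is a random variable on $\bits^n$ of min-entropy at least $k$, meaning that no value has probability above $2^{-k}$. For integer $k$, every such source is a convex combination of uniform distributions on sets of size $2^k$. Closeness of distributions refers to statistical distance.

A {\em seeded map} from $n$ bits to $m$ bits with seed length $d$ is a family of functions $F_s:\bits^n\to\bits^m$ indexed by $s\in\bits^d$. Seeds are always uniform and independent of the source. The map is {\em explicit} if $F_s(x)$ can be computed from $x$, $s$ and the parameters in polynomial time.

\begin{definition}[Ambiguity]
For a function $A$ on a finite set $T$, we write $\amb(A,T)\leq g$ if $A$ takes each value at most $2^g$ times on $T$.
\end{definition}

\begin{definition}[Hash]
A seeded map $F$ on $n$ bits is an {\em $(h\to g,\eps)$-hash} if for every $T\subseteq\bits^n$ with $|T|\leq2^h$ there are sets $T_s\subseteq T$ such that
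\[
\amb(F_s,T_s)\leq g\ \text{ for every } s,\qquad\text{and}\qquad \E_s|T\setminus T_s|\leq\eps|T|.
\]
\end{definition}

Informally, $F$ misses at most $g$ out of $h$ bits of entropy. A $(k\to0,\eps)$-hash is a lossless condenser.

\begin{proposition}
\label{prop:entropy}
Let $k,g\geq0$ be integers, and let $F$ be a $(k\to g,\eps)$-hash on $n$ bits with output length at least $k$. For every $(n,k)$-source $\X$, the variable $F_s(\X)$ is $\eps_s$-close to having min-entropy $k-g$, where $\E_s\eps_s\leq\eps$.
\end{proposition}
\begin{proof}
By convexity we may take $\X$ uniform on a set $T$ of size $2^k$. There are at least $|T|$ possible outputs. So we can redefine $F_s$ on $T\setminus T_s$, using distinct values outside $F_s(T_s)$. The new function has ambiguity at most $g$ on all of $T$.
\end{proof}

\subsection{Properties of hashes}

The first lemma says that a hash can be applied to one function of the source, conditioned on another.

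\begin{lemma}[Composition]
\label{lem:compose}
Let $A$ and $B$ be functions on a finite set $T$, where $B$ takes values in $\bits^n$. Let $b,h\geq0$ be integers with
\[
\amb(A,T)\leq b+h\qquad\text{and}\qquad\amb((A,B),T)\leq b.
\]
If $F$ is an $(h\to g,\eps)$-hash on $n$ bits, then there are sets $T_s\subseteq T$ with $\amb((A,F_s\circ B),T_s)\leq b+g$ and $\E_s|T\setminus T_s|\leq\eps|T|$.
\end{lemma}
\begin{proof}
List each fiber of $A$ so that points with the same value of $B$ are consecutive, and deal the list cyclically into $2^b$ piles. Each pile has at most $2^h$ points, and $B$ is injective on it. Apply the definition of a hash to the image of each pile under $B$, and let $T_s$ consist of all the points that are kept. A fiber of $(A,F_s\circ B)$ in $T_s$ meets at most $2^b$ piles, each in at most $2^g$ points.
\end{proof}

We record two special cases. Let $F$ be an $(h\to g,\eps)$-hash, where $h\geq g\geq 0$ are integers, and let $F'$ have an independent seed.
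\begin{itemize}
\item {\em Serial composition.} If $F'$ is an $(h-g\to g',\eps')$-hash on the outputs of $F$, then $F'\circ F$ is an $(h\to g+g',\eps+\eps')$-hash. (Take $A$ constant, $B=F_s$ and $b=g$.)
\item {\em Parallel composition.} If $F'$ is a $(g\to g',\eps')$-hash on the inputs of $F$, then $(F,F')$ is an $(h\to g',\eps+\eps')$-hash. (Take $A=F_s$, $B$ the identity and $b=0$.)
\end{itemize}

The second lemma shows that a map is a hash by looking at two seeds at a time. From now on $\ell$ is a positive integer and
\[
\eta=2^{(1-\ell)/2}.
\]

\begin{lemma}
\label{lem:pairs}
Let $F$ have seed length $\ell$. Suppose that for all seeds $s\neq s'$, all real $0<M\leq2^{h-g}$, and all sets $P,Q$ of size at most $M$,
\[
|\{x: F_s(x)\in P,\ F_{s'}(x)\in Q\}|\leq2^{g-\ell}M.
\]
Then $F$ is an $(h\to g,\eta)$-hash.
\end{lemma}
\begin{proof}
Let $0<|T|\leq2^h$ and put $M=2^{-g}|T|$. At most $M$ values have more than $2^g$ preimages in $T$ under $F_s$. Let $H_s\subseteq T$ be the set of these preimages, and let $T_s=T\setminus H_s$. By hypothesis $|H_s\cap H_{s'}|\leq2^{-\ell}|T|$ for $s\neq s'$. Writing $p(x)=\Pr_s[x\in H_s]$, we get
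\[
\bigl(\E_{x\in T}\,p(x)\bigr)^2\leq\E_{x\in T}\,p(x)^2=\E_{s,s'}\frac{|H_s\cap H_{s'}|}{|T|}\leq\Pr[s=s']+2^{-\ell}=\eta^2.\qedhere
\]
\end{proof}

\subsection{A small-bias generator}

We use a form of the powering generator of Alon, Goldreich, H{\aa}stad and Peralta~\cite{AGHP}. Fix positive integers $m$ and $r$. For $\lambda\in\F_{2^r}$ and $u=(u_1,u_2)\in\F_{2^r}^2$, let $G_\lambda(u)$ be the first $m$ bits of
\[
\lambda u_1\cdot\bigl(1,u_2,u_2^2,\ldots,u_2^{\lceil m/r\rceil-1}\bigr).
\]
Note that $G_\lambda+G_{\lambda'}=G_{\lambda+\lambda'}$. In each use, $m$ is the length of the string to which $G_\lambda(u)$ is added.

\begin{lemma}
\label{lem:bias}
Let $\lambda\neq0$, let $u$ be uniform, and put $\beta=(m/r)2^{-r}$.
\begin{enumerate}
\item For all $P,Q\subseteq\bits^m$,
\[
\sum_{v\in P}\Pr_u[v+G_\lambda(u)\in Q]\leq2^{-m}|P||Q|+\beta\sqrt{|P||Q|}.
\]
\item If $\V$ is an $(m,m-g)$-source independent of $u$, then $\V+G_\lambda(u)$ is $\beta2^{g/2}$-close to uniform.
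\end{enumerate}
\end{lemma}
\begin{proof}
A nonempty parity of the bits of $G_\lambda(u)$ equals $\mathrm{Tr}(\lambda u_1p(u_2))$ for some nonzero polynomial $p$ of degree less than $m/r$. Its bias is $\Pr[p(u_2)=0]\leq\beta$. Hence convolution with the distribution of $G_\lambda(u)$ fixes the constant functions, and has $\ell_2$ operator norm at most $\beta$ on their orthogonal complement. Applying this to the indicators of $P$ and $Q$ gives item 1. For item 2, the distribution of $\V$ has $\ell_2$ norm at most $2^{(g-m)/2}$, and passing from $\ell_2$ to $\ell_1$ costs a factor $2^{m/2}$.
\end{proof}

\section{Hashes with short seeds}
\label{sec:blocks}

We now construct the three hashes used in a round (Lemmas~\ref{lem:high}, \ref{lem:low} and~\ref{lem:trim}). Each has seed length $O(\ell)$ and error $O(\eta)$, however long its input is. The first two rest on the incidence theorem of Bourgain, Katz and Tao~\cite{BKT}, extended to small sets by~\cite{BGK}. We use it in the form stated by Zuckerman~\cite{Zuc}.

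\begin{theorem}[Incidence theorem \cite{BKT,BGK,Zuc}]
\label{thm:incidence}
There are absolute constants $c,\gamma>0$ such that the following holds. Let $q=2^r$ with $r$ prime, and let $M\leq q^{1.9}$. Then at most $M$ points and at most $M$ lines in $\F_q^2$ have at most $cM^{3/2-\gamma}$ incidences.
\end{theorem}

\begin{proposition}
\label{prop:basic}
There are constants $2/3<\nu<\mu<1$ and $c_0\geq6$ such that, for all integers $n,h$ with $c_0\ell\leq h\leq0.9n$, there is an explicit $(h\to h-\lceil\mu h\rceil,\eta)$-hash from $n$ bits to $\lfloor\nu n\rfloor$ bits with seed length $\ell$.
\end{proposition}
\begin{proof}
After decreasing $\gamma$ we may write $\gamma=6\alpha$, where $\alpha\leq0.01$ is rational. Put $\nu=2/3+\alpha$ and $\mu=2/3+2\alpha$. Let $r$ be the least prime that is at least $n/3$, and let $q=2^r$. If $c_0$ is large, then $r\geq\ell$, and $2r\leq\nu n$ by the prime number theorem. Regard the input as $(x,y,z)\in\F_q^3$ and the seed as an element of $\F_q$, and define
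\[
F_s(x,y,z)=(x+sy,\ z+sxy).
\]

We verify the hypothesis of Lemma~\ref{lem:pairs} with $g=h-\lceil\mu h\rceil$. Let $s\neq s'$, and write $F_s(x,y,z)=(u,v)$ and $F_{s'}(x,y,z)=(u',v')$. These two values determine $(x,y,z)$. In characteristic two,
\[
uu'=x^2+(s+s')xy+ss'y^2\qquad\text{and}\qquad s'u^2+su'^2=(s+s')(x^2+ss'y^2).
\]
Since $v+v'=(s+s')xy$, it follows that
\[
\Bigl(v+\frac{s'u^2}{s+s'}\Bigr)=u'\cdot u+\Bigl(v'+\frac{su'^2}{s+s'}\Bigr).
\]
So the point $(u,v+s'u^2/(s+s'))$ lies on the line with slope $u'$ and intercept $v'+su'^2/(s+s')$. The point is an injective function of $(u,v)$, and the line is an injective function of $(u',v')$. The set to be counted in Lemma~\ref{lem:pairs} therefore injects into the set of incidences between at most $M$ points and at most $M$ lines.

We have $M\leq2^{\mu h+1}\leq2^{1.86r+1}\leq q^{1.9}$ when $c_0$ is large, so Theorem~\ref{thm:incidence} applies. Also $(1/2-\gamma)\mu\leq1/3-3\alpha$ and $g\geq(1/3-2\alpha)h-1$. The number of incidences is thus at most
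\[
cM^{1/2-\gamma}\cdot M\leq2c\,2^{(1/3-3\alpha)h}M\leq4c\,2^{g-\alpha h}M\leq2^{g-\ell}M,
\]
where the last step holds because $h\geq c_0\ell$ and $c_0$ is large.
\end{proof}

We iterate this hash. Put $n_0=n$, $h_0=h$, $n_{i+1}=\lfloor\nu n_i\rfloor$ and $h_{i+1}=\lceil\mu h_i\rceil$. Then $\mu^ih\leq h_i\leq h$ and $n_i\leq\nu^in$. Suppose that
\begin{equation}
\label{eq:legal}
c_0\ell\leq h_i\leq0.9n_i\qquad\text{for all } i<t.
\end{equation}
Then serial composition gives an explicit $(h\to h-h_t,t\eta)$-hash from $n$ bits to $n_t$ bits with seed length $t\ell$. We call it the {\em $t$-fold iterate}.

The next lemma takes a source of constant rate and outputs a constant fraction of its entropy at rate $0.9$.

\begin{lemma}[Raising the rate]
\label{lem:high}
For every $\rho\in(0,1)$ there are constants $\kappa_0\in(0,1]$ and $c_1$ such that the following holds. For all integers $n,h$ with $\max(\rho n,c_1\ell)\leq h\leq n$, there is an explicit $(h\to h-e,c_1\eta)$-hash from $n$ bits to $z$ bits with seed length at most $c_1\ell$. Here $e$ and $z$ are integers, computable from $n$ and $h$, with
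\[
\kappa_0h\leq e\leq h\qquad\text{and}\qquad e\leq z\leq10e/9.
\]
\end{lemma}
\begin{proof}
Choose $t_0$ with $\rho(\mu/\nu)^{t_0}>0.9$, and put $\kappa_0=\mu^{t_0}$ and $c_1=\max(t_0,c_0/\kappa_0)$. There is a first $t\leq t_0$ with $h_t>0.9n_t$, and \eqref{eq:legal} holds for it. Take the $t$-fold iterate, with $e=h_t$ and $z=\max(n_t,e)$.
\end{proof}

The following lemma keeps most of the entropy of a source of low rate. It is important that the rate may be arbitrarily small.

\begin{lemma}[Shortening]
\label{lem:low}
There are positive integers $K$ and $c_2$ such that, for all integers $n,h$ with $0\leq h\leq n/K$, there is an explicit $(h\to h/256+c_2\ell,\ c_2\eta)$-hash from $n$ bits to at most $n/256$ bits with seed length at most $c_2\ell$.
\end{lemma}
\begin{proof}
Since $\nu<\mu<1$, we can fix $t$ such that $p=\lceil6\mu^{-t}\rceil$ satisfies $p\nu^t\leq1/256$. Let $K=2^{t+1}$.

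Consider any integer $h'$ with $c_0\mu^{-t}\ell\leq h'\leq n/K$, and start the iteration from $(n,h')$. We have $n_{i+1}\geq n_i/2$ whenever $n_i\geq6$. By induction, $n_i\geq n/2^i\geq2h'$ for $i\leq t$, so \eqref{eq:legal} holds. The $t$-fold iterate is then an $(h'\to h'',t\eta)$-hash with output length at most $\nu^tn$, for some integer $h''\leq(1-\mu^t)h'$.

Now begin with the empty map, which is an $(h\to h,0)$-hash. Repeatedly compose it in parallel with the $t$-fold iterate for the current ambiguity bound $h'$. Stop after $p$ compositions, or earlier if $h'<c_0\mu^{-t}\ell$. The output has at most $p\nu^tn\leq n/256$ bits. Since $(1-\mu^t)^p\leq\exp(-6)<1/256$, the lemma holds for any integer $c_2\geq\max(pt,c_0\mu^{-t})$.
\end{proof}

The third hash is for a string whose entropy falls short of its length by $\Delta$. It reduces this deficiency to $\lceil2\Delta/3\rceil$ and uses up $2\Delta$ bits of the string.

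\begin{lemma}[Trimming]
\label{lem:trim}
Let $m,\Delta$ be integers with $m>2\Delta$ and $\Delta\geq3\max(\ell+1,\log(m/\Delta))$. Write an $m$-bit string as $(v,y)$, where $y$ has $2\Delta$ bits. Using $G$ with $r=\Delta$, define
\[
R_s(v,y)=v+G_s(y)\qquad(s\in\bits^\ell).
\]
Then $R$ is an $(m-\Delta\to\lceil5\Delta/3\rceil,\eta)$-hash from $m$ bits to $m-2\Delta$ bits. Moreover, for each $s$ the pair $(R_s(v,y),y)$ determines $(v,y)$.
\end{lemma}
\begin{proof}
The last assertion is clear. For the first we use Lemma~\ref{lem:pairs} with $g=\lceil5\Delta/3\rceil$ and $M\leq2^{m-\Delta-g}$. After the substitution $v'=v+G_s(y)$, we must count the pairs $(v',y)$ with $v'\in P$ and $v'+G_{s+s'}(y)\in Q$. In Lemma~\ref{lem:bias} we have $\beta\leq(m/\Delta)2^{-\Delta}\leq2^{-2\Delta/3}$. So the number of pairs is at most
\[
2^{2\Delta}\bigl(2^{2\Delta-m}M^2+\beta M\bigr)\leq\bigl(2^{3\Delta-g}+2^{4\Delta/3}\bigr)M\leq2^{4\Delta/3+1}M\leq2^{g-\ell}M.\qedhere
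\]
\end{proof}

\section{The ladder condenser}
\label{sec:ladder}

In this section we prove our main technical result. It compresses a source of entropy $k$ into exactly $k$ bits, and misses very little of the entropy.

\begin{theorem}
\label{thm:main}
Let $n\geq k\geq1$ and $j\geq1$ be integers, and put $D=j\log(2j/\eps)$. There is an explicit $(k\to g,\eps)$-hash from $n$ bits to $k$ bits with seed length $O(D)$, where $g$ is an integer with
\[
g\leq2^{-j}n+O(D).
\]
The implied constants are absolute.
\end{theorem}

\subsection{Parameters and invariants}

We may assume $2^j\leq2n$. Otherwise we decrease $j$ until this holds, and the term $2^{-j}n\leq1$ is absorbed in $O(D)$.

Take $K$ and $c_2$ from Lemma~\ref{lem:low}. Then take $\kappa_0$ and $c_1$ from Lemma~\ref{lem:high} with $\rho=1/(3200K)$. Put
\[
\kappa=\kappa_0/600\qquad\text{and}\qquad\tau=\lceil j/\kappa\rceil.
\]
Let $\ell$ be the least positive integer with $\tau(c_1+1+jc_2)\eta\leq\eps$. Then $\ell=O(\log(2j/\eps))$ and $\tau\ell=O(D)$. Finally let
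\[
w^*=2^{-j}n+c_3\tau\ell,
\]
where $c_3$ is a constant that is large in terms of $c_1$ and $c_2$.

The construction maintains four non-negative numbers: a rational {\em scale} $w$, and integers $g$, $\Delta$ and $a$. They depend only on $n,k,j,\eps$ and the number of rounds completed, and never on the input or the seeds. We write
\[
\Phi=g+6\Delta\qquad\text{and}\qquad b_i=a+\lceil w/16^i\rceil\quad(0\leq i\leq j+1).
\]
The construction also maintains strings $U,V_1,\ldots,V_j$. Once the seeds used so far are fixed, these are functions of the input $x$. We always let $V_{j+1}=x$.

For the analysis, fix $T_0\subseteq\bits^n$ with $|T_0|\leq2^k$. We maintain a set $T\subseteq T_0$ of surviving inputs, which depends on the seeds used so far, such that the following invariants hold.
\begin{enumerate}
\item[(I1)] $\Phi\leq\min(k,w)$.
\item[(I2)] $U$ has length $k-g+\Delta$, and $\amb(U,T)\leq g$.
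\item[(I3)] For $1\leq i\leq j$, the length of $V_i$ is at most $16^iKw$, and $\amb((U,V_i),T)\leq b_i$.
\end{enumerate}

Initially $w=n$, $g=k$ and $\Delta=a=0$. The string $U$ is empty, every $V_i$ equals $x$, and $T=T_0$. The invariants hold.

We perform rounds as long as $w>w^*$. Primes denote the values after a round. Every round sets
\[
w'=(1-\kappa)w\qquad\text{and}\qquad a'=a+c_2\ell+1.
\]
Since $(1-\kappa)^\tau\leq2^{-j}$, there are at most $\tau$ rounds. So at the start of any round $a+1\leq\tau(c_2\ell+1)$, and our choice of $c_3$ ensures that
\begin{equation}
\label{eq:large}
n\leq2^jw,\qquad a+1\leq\frac{w}{300},\qquad c_1\ell\leq\frac{w}{200},\qquad 3(\ell+j+14)\leq\frac{w}{14}.
\end{equation}
By the first of these inequalities, both assertions of (I3) then hold for $i=j+1$ too.

\subsection{One round}

A round has two steps, each with a fresh seed. The first step updates $U$ and may set aside a string $y$. Unless stated otherwise, $y$ is empty.

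\step{{\bf Step 1:} Carry out the first of the following cases that applies.
\begin{itemize}
\item {\em Trim}, if $\Delta\geq w/14$. Write $U=(v,y)$, where $y$ has $2\Delta$ bits. Let $U'=R_s(v,y)$, $g'=g+\lceil5\Delta/3\rceil$ and $\Delta'=\lceil2\Delta/3\rceil$.
\item {\em Extend}, if $g\geq w/14$. Let $F$, $e$ and $z$ be given by Lemma~\ref{lem:high} for input length $\lfloor16Kw\rfloor$ and $h=g-b_1$. Let $U'=(U,F_s(V_1))$, $g'=g-e$ and $\Delta'=\Delta+z-e$.
\item {\em Wait}, otherwise. Let $U'=U$, $g'=g$ and $\Delta'=\Delta$.
\end{itemize}
Then let $W_0$ be empty, and let $W_i=(y,V_i)$ for $1\leq i\leq j+1$.}

\begin{claim}
\label{clm:one}
Step 1 is well defined. After deleting an expected fraction at most $(c_1+1)\eta$ of $T$, the invariants (I1) and (I2) hold for $U',g',\Delta',w'$. Moreover, for $0\leq i\leq j+1$ the length of $W_i$ is at most $2\cdot16^iKw$, and $\amb((U',W_i),T)\leq b_i$.
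\end{claim}
\begin{proof}
We treat the three cases in turn.

{\em Trim.} Let $m=k-g+\Delta$ be the length of $U$. Since $\Phi\leq k$, we have $7\Delta\leq m\leq2n$. Thus $m/\Delta\leq28n/w\leq2^{j+5}$, and \eqref{eq:large} shows that Lemma~\ref{lem:trim} applies. Use Lemma~\ref{lem:compose} with $A$ constant, $B=U$, $b=g$ and $h=k-g=m-\Delta$. After an expected $\eta$ fraction of $T$ is deleted, it gives $\amb(U',T)\leq g'$. The length of $U'$ is $k-g-\Delta=k-g'+\Delta'$. Since $\Delta\geq42$,
\[
\Phi'\leq g+\frac{5\Delta}{3}+4\Delta+7=\Phi-\frac{\Delta}{3}+7\leq\Phi-\frac{\Delta}{6}\leq\Phi-\kappa w.
\]

{\em Extend.} We have $h\leq g\leq w$, and by \eqref{eq:large},
\[
h\geq\frac{w}{14}-\frac{w}{16}-(a+1)\geq\frac{w}{200}\geq\max(\rho\cdot16Kw,\ c_1\ell).
\]
So Lemma~\ref{lem:high} applies. Use Lemma~\ref{lem:compose} with $A=U$, $B=V_1$ and $b=b_1$. After an expected $c_1\eta$ fraction of $T$ is deleted, it gives $\amb(U',T)\leq b_1+h-e=g'$. The length of $U'$ is $k-g+\Delta+z=k-g'+\Delta'$. Both $g'$ and $\Delta'$ are non-negative, and
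\[
\Phi'=\Phi-e+6(z-e)\leq\Phi-\frac{e}{3}\leq\Phi-\frac{\kappa_0w}{600}=\Phi-\kappa w.
\]

{\em Wait.} Here $\Phi'=\Phi<7w/14\leq w'$, and nothing is deleted.

In every case $\Phi'\leq\Phi\leq k$ and $\Phi'\leq w'$, which proves (I1) and (I2). In every case $y$ has at most $2\Delta\leq w$ bits, and $(U',y)$ determines $U$ once the seed is fixed. So for $i\geq1$ the pair $(U',W_i)$ determines $(U,V_i)$, and the assertions about $W_i$ follow from (I3). For $i=0$ they follow from $g'\leq\Phi'\leq w\leq b_0$.
\end{proof}

The second step rebuilds the ladder. For $1\leq i\leq j$, let $C^{(i)}$ be the hash of Lemma~\ref{lem:low} for input length $\lfloor2\cdot16^{i+1}Kw\rfloor$ and $h=b_{i-1}-b_{i+1}$. That lemma applies because
\begin{equation}
\label{eq:gap}
0\leq b_{i-1}-b_{i+1}\leq\lceil w/16^{i-1}\rceil-1\leq w/16^{i-1}\leq w.
\end{equation}

\step{{\bf Step 2:} Pick a single seed $s$ of $c_2\ell$ bits. For each $1\leq i\leq j$, let $V_i'=\bigl(W_{i-1},\,C^{(i)}_s(W_{i+1})\bigr)$.}

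\begin{claim}
\label{clm:two}
After deleting a further expected fraction at most $jc_2\eta$ of $T$, invariant (I3) holds for $U',V_i',w',a'$.
\end{claim}
\begin{proof}
Fix all earlier seeds, including that of Step 1. This fixes the set $T$ and the functions $U'$ and $W_i$. Since $w'\geq w/2$, the length of $V_i'$ is at most
\[
2\cdot16^{i-1}Kw+\frac{2\cdot16^{i+1}Kw}{256}=\frac{16^iKw}{4}\leq16^iKw'.
\]
By Claim~\ref{clm:one} we may use Lemma~\ref{lem:compose} with $A=(U',W_{i-1})$, $B=W_{i+1}$, $b=b_{i+1}$ and $h=b_{i-1}-b_{i+1}$. It gives sets $T^{(i)}_s$ that omit an expected fraction at most $c_2\eta$ of $T$. By \eqref{eq:gap} they satisfy
\[
\amb\bigl((U',V_i'),T^{(i)}_s\bigr)\leq b_{i+1}+\frac{w}{256\cdot16^{i-1}}+c_2\ell
\leq a'+\frac{2w}{16^{i+1}}\leq a'+\frac{w'}{16^i}.
\]
Replace $T$ by $\bigcap_iT^{(i)}_s$. The bound on the deleted fraction is a union bound, so it does no harm that all $i$ share one seed.
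\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

By Claims~\ref{clm:one} and~\ref{clm:two}, the invariants hold when the process stops. The expected fraction of $T_0$ that has been deleted is at most $\tau(c_1+1+jc_2)\eta\leq\eps$. Each round uses $O(\ell)$ seed bits, so the total is $O(\tau\ell)=O(D)$.

If $U$ has at most $k$ bits, we pad it to $k$ bits and output it. The ambiguity on $T$ is at most $g$. Otherwise we drop its last $\Delta-g$ bits and output the remaining $k$ bits. The ambiguity is then at most $g+(\Delta-g)=\Delta$. By (I1), both $g$ and $\Delta$ are at most $w^*=2^{-j}n+O(D)$.

Every string in the construction has length $O(16^jn)=O(n^5)$, and we evaluate $O(j^2)$ explicit hashes. So the map is explicit. \qed

\section{Mergers with exponentially shorter seeds}
\label{sec:merger}

We use the definitions of~\cite{DKSS}. A random variable on $(\bits^N)^\Lambda$ is {\em somewhere-random} if it is a convex combination of random variables each of which has a uniformly distributed block. A seeded map from $\Lambda N$ bits to $N$ bits is an {\em $(m,\eps)$-merger} if its output on every somewhere-random input is $\eps$-close to having min-entropy $m$.

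\begin{theorem}
\label{thm:merger}
For all $N,\Lambda,\delta,\eps$ there is an explicit $((1-\delta)N,\eps)$-merger for $\Lambda$ blocks of length $N$, with seed length
\[
O\left(\log\frac{\Lambda}{\delta}\cdot\log\frac{\log(\Lambda/\delta)}{\eps}\right).
\]
The guarantee on the output holds for every $(\Lambda N,N)$-source.
\end{theorem}
\begin{proof}
A somewhere-random input is a $(\Lambda N,N)$-source, so it suffices to treat such sources. Apply Theorem~\ref{thm:main} with $n=\Lambda N$, $k=N$, $j=\lceil\log(2\Lambda/\delta)\rceil$ and error $\eps/2$. By Proposition~\ref{prop:entropy} the output is $\eps/2$-close to having min-entropy $N-g$, where $g\leq\delta N/2+cD$ for an absolute constant $c$. If $cD\leq\delta N/2$ we are done.

Otherwise $g\leq2cD$ and $N\leq2cD/\delta$. Then $r=g+\lceil\log(2N/\eps)\rceil$ is $O(D)$. Add $G_1(u)$ to the output, where $u$ is a fresh seed of $2r$ bits. By item 2 of Lemma~\ref{lem:bias}, the result is $\eps$-close to uniform.
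\end{proof}

\section{Extractors with small entropy loss}
\label{sec:extractor}

A seeded map $E$ from $n$ bits to $m$ bits is a {\em $(k,\eps)$-extractor} if $E_s(\X)$, for a random seed $s$, is $\eps$-close to uniform for every $(n,k)$-source $\X$. It is {\em strong} if the pair $(s,E_s(\X))$ is $\eps$-close to uniform. We prove the following two theorems.

\begin{theorem}[Optimal entropy loss]
\label{thm:all}
For all integers $n\geq k\geq4$ and all $\eps$, each of the following can be constructed explicitly on $n$ bits with seed length
\[
O\left(\log n+\log k\cdot\log\frac{\log k}{\eps}\right).
\]
\begin{enumerate}
\item A strong $(k,\eps)$-extractor with output length $m=\lfloor k-2\log(1/\eps)-1\rfloor$, provided $m\geq1$.
\item A lossless condenser, that is, a $(k\to0,\eps)$-hash, with output length $m=k+\lceil\log(4/\eps)\rceil$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Tradeoff between seed and loss]
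\label{thm:tradeoff}
For all integers $n\geq k\geq1$ and all $\delta,\eps$, there is an explicit $(k,\eps)$-extractor on $n$ bits with output length $m\geq(1-\delta)k$ and seed length
\[
O\left(\log n+\log\frac1\delta\cdot\log\frac{\log(1/\delta)}{\eps}\right).
\]
\end{theorem}

In Theorem~\ref{thm:tradeoff} the seed length is $O(\log n)$ when $\eps=1/\polylog(n)$ and $\delta=n^{-1/\log\log n}$. It is also $O(\log n)$ when $\eps=2^{-\log^\theta n}$ and $\delta=2^{-\log^{1-\theta}n}$ for a constant $0<\theta<1$. This is the range of errors in which~\cite{TU} obtain $\delta=1/\polylog(n)$.

\subsection{Reducing the input length}

We need two results of Guruswami, Umans and Vadhan.

\begin{theorem}[\cite{GUV}]
\label{thm:guv}
For all integers $n\geq k\geq1$ and all $\eps$, there are explicit seeded maps on $n$ bits, with seed length $d=O(\log(n/\eps))$, of the following kinds.
\begin{enumerate}
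\item A map $F$ with output length $2k+O(\log(n/\eps))$ such that $|\bigcup_sF_s(T)|\geq(1-\eps)2^d|T|$ whenever $|T|\leq2^k$.
\item A $(k,\eps)$-extractor with output length at least $k/2$.
\end{enumerate}
\end{theorem}

The map in item 1 satisfies $\E_s|F_s(T)|\geq(1-\eps)|T|$. Keeping one preimage of each value shows that it is a $(k\to0,\eps)$-hash. (For $k>n$ the identity map serves the same purpose, and for $k=0$ the empty map.) Composing it serially with the hash of Theorem~\ref{thm:main}, with $j+1$ in place of $j$, gives the following.

\begin{corollary}
\label{cor:main}
Let $n\geq k\geq1$ and $j\geq1$, and put $d_0=\log n+j\log(2j/\eps)$. There is an explicit $(k\to g,\eps)$-hash from $n$ bits to $k$ bits with seed length $O(d_0)$, where $g\leq2^{-j}k+O(d_0)$ is an integer.
\end{corollary}

\subsection{Proof of Theorem~\ref{thm:all}}

Take $j=\lceil\log k\rceil$ and error $\eps/4$ in Corollary~\ref{cor:main}. Then $d_0$ is within the claimed seed length, and $g=O(d_0)$. Compose this hash in parallel with the $(g\to0,\eps/4)$-hash from Theorem~\ref{thm:guv}. We obtain a $(k\to0,\eps/2)$-hash $F$ with seed length $O(d_0)$ and output length $n'=k+O(d_0)$.

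Let $m$ be the output length in either part of the theorem. By padding we may assume $n'\geq\max(k,m)$. Then $b=n'-m$ is $O(d_0)$. Write an $n'$-bit string as $(v,y)$, where $v$ has $m$ bits and $y$ has $b$ bits. Put $r=b+\lceil\log(4m/\eps)\rceil$ and regard $y$ as an element of $\F_{2^r}$. For a fresh seed $u$ of $2r=O(d_0)$ bits, define
\[
H_u(v,y)=v+G_y(u).
\]
In both parts the final map is $H_u\circ F_s$.

\begin{claim}
\label{clm:collide}
For every $S\subseteq\bits^{n'}$, the expected number of ordered pairs of distinct points of $S$ on which $H_u$ agrees is at most $2^{-m}|S|^2+(\eps/4)|S|$.
\end{claim}
\begin{proof}
Let $S_y=\{v:(v,y)\in S\}$. Distinct points with the same $y$ never collide. For $y\neq y'$, the points $(v,y)$ and $(v',y')$ collide exactly when $v+G_{y+y'}(u)=v'$. By Lemma~\ref{lem:bias} and the Cauchy--Schwarz inequality, the expectation is at most
\[
\sum_{y,y'}\Bigl(2^{-m}|S_y||S_{y'}|+\beta\sqrt{|S_y||S_{y'}|}\Bigr)\leq2^{-m}|S|^2+\beta2^b|S|.
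\]
Finally, $\beta2^b\leq m2^{b-r}\leq\eps/4$.
\end{proof}

For part 2, apply the claim to $S=F_s(T_s)$ and delete every point that takes part in a collision. The expected fraction deleted is at most $2^{k-m}+\eps/4\leq\eps/2$. So the total error is at most $\eps$.

For part 1, first let $\Y$ be uniform on a set $S\subseteq\bits^{n'}$ of size $2^k$. By the claim, the collision probability of $H_u(\Y)$, averaged over $u$, is at most $2^{-m}+2^{1-k}$. By the Cauchy--Schwarz inequality, the average distance of $H_u(\Y)$ from uniform is at most $\frac12\sqrt{2^{m+1-k}}\leq\eps/2$. By convexity the same holds for every $(n',k)$-source $\Y$. By Proposition~\ref{prop:entropy}, $F_s(\X)$ is $\eps_s$-close to such a source, where $\E_s\eps_s\leq\eps/2$. Hence the distance of $H_u(F_s(\X))$ from uniform, averaged over $(s,u)$, is at most $\eps$. \qed

\subsection{Proof of Theorem~\ref{thm:tradeoff}}

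It suffices to achieve error $4\eps$. Apply Corollary~\ref{cor:main}, with $j$ to be chosen below. By Proposition~\ref{prop:entropy}, at the cost of error $\eps$ we may assume that its output is a $(k,k-g)$-source. We finish with the method of Goldreich and Wigderson~\cite{GW} for sources of high min-entropy.

Put $r=g+\lceil\log(k/\eps)\rceil$, and split the source as $(\V,\Y)$, where $\Y$ has $5r$ bits. (If $5r\geq k$, this stage outputs the empty string.) Then $\V$ is a $(k-5r,k-5r-g)$-source. Except with probability $\eps$, it takes a value of probability at least $\eps2^{5r-k}$. Conditioned on any such value, $\Y$ has min-entropy at least $5r-g-\log(1/\eps)\geq4r$.

Use item 2 of Theorem~\ref{thm:guv}, with a fresh seed of $O(\log(k/\eps))$ bits, to extract a $2r$-bit string $u$ from $\Y$. The pair $(\V,u)$ is $2\eps$-close to one in which $u$ is uniform and independent of $\V$. By item 2 of Lemma~\ref{lem:bias}, $\V+G_1(u)$ is therefore $3\eps$-close to uniform.

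We have produced at least $k-5r\geq k-5\cdot2^{-j}k-O(d_0)$ bits. Take $j=\lceil\log(5/\delta)\rceil$, and append $O(d_0)$ fresh seed bits to the output. The output length is now at least $(1-\delta)k$, and the seed length is $O(d_0)$. \qed

\paragraph{Remark.}
It remains open to achieve optimal entropy loss with a seed of $O(\log(n/\eps))$ bits for all $k$. Our proof needs every one of its $O(\log k)$ rounds to succeed, so each round is given $\Theta(\log(\log k/\eps))$ fresh bits. For constant $\eps$ this union bound is the only source of the factor $\log\log k$. It is also the reason that Theorem~\ref{thm:all} does not improve on~\cite{GUV} when $\eps\leq k^{-\Omega(1)}$.

\end{document}
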